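# Stability of ferromagnetic steady states for the Hartree–Fock equation for infinitely many fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Hartree–Fock equation for spin-½ fermions with a repulsive contact interaction, known as the Stoner model. We prove that all of its ferromagnetic thermal equilibria are asymptotically stable, and that small perturbations scatter. The temperature is any positive number, the coupling is arbitrary, and no spectral hypothesis is made. These states break the spin symmetry, so the Penrose condition fails. They carry spin waves whose damping rate is exponentially small at long wavelengths. The proof combines linear response theory, averaging and orthonormal Strichartz estimates, a moment hierarchy, and a bilinear estimate for the resonances between spin waves and fast particles.

**Contents.** 1. Introduction. 2. Notations. 3. Proof of the main Theorem 1.1. 4. Linear analysis. 5. Study of the resonant quadratic term. 6. Remaining nonlinear terms. 7. Proof of Corollary 1.2. Appendix A. Technical results.

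## 1. Introduction

This paper concerns the initial value problem

$$
i\partial_t\gamma=[-\Delta+U J(R_\gamma),\gamma],\qquad \gamma(0)=\gamma_0,\qquad J(R)=(\operatorname{tr}R)\,\mathrm{Id}-R. \tag{1.1}
$$

Here $\gamma(t)$ is a bounded self-adjoint operator on $L^2(\mathbb R^3;\mathbb C^2)$, $R_\gamma(x)=\gamma(x,x)$ is its $2\times2$ density, and $U>0$. This is the Hartree–Fock equation for the pair potential $U\delta$. The two parts of $J$ are the direct and exchange terms, and they have the same strength. The equation is invariant under constant spin rotations $\gamma\mapsto u\gamma u^*$, $u\in SU(2)$.

### 1.1. Steady states

Fix $\beta>0$ and $\mu\in\mathbb R$, and let

$$
f(e)=\frac1{1+e^{\beta e}},\qquad \mathfrak n(a)=(2\pi)^{-3}\int_{\mathbb R^3} f(|\xi|^2-a)\,d\xi .
$$

Suppose that

$$
n_\sigma=\mathfrak n(\mu_\sigma)\quad(\sigma=\uparrow,\downarrow),\qquad \mu_\uparrow=\mu-Un_\downarrow,\qquad \mu_\downarrow=\mu-Un_\uparrow .
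$$

Put $e_\sigma(\xi)=|\xi|^2-\mu_\sigma$, $g_\sigma=f(e_\sigma)$, $D=-i\nabla$ and $H=\operatorname{diag}(e_\uparrow(D),e_\downarrow(D))$. Then $\gamma_{\rm eq}=f(H)$ is a steady state of (1.1) with infinitely many particles. It is *ferromagnetic* if

$$
b:=\mu_\uparrow-\mu_\downarrow=U(n_\uparrow-n_\downarrow)>0 .
$$

The decreasing map $n\mapsto\mathfrak n(\mu-Un)$ has a unique fixed point $n_*$, which gives the paramagnetic state. Under Stoner's criterion $U\mathfrak n'(\mu-Un_*)>1$, its second iterate is bounded and has slope larger than $1$ at $n_*$. It then has another fixed point $n_\uparrow>n_*$, and a ferromagnetic state exists. For any $U$ and $\beta$, this happens when $\mu$ is large.

### 1.2. A mean-field model of itinerant magnetism

These states are Stoner's description of ferromagnetism in metals [25]. Their spin waves are classical in physics at the linearised level [15, 17]. Spin symmetry breaking in translation-invariant Hartree–Fock theory was studied variationally by Gontier and Lewin [11]. The question addressed here is whether the ordered state is asymptotically stable under the nonlinear flow.

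For scalar equations, the stability theory of homogeneous gases began with Lewin and Sabin [21]. It was developed by Chen, Hong and Pavlović [6], Collot and de Suzzoni [8], Hadama [14], and Borie, Hadama and Sabin [5]. The exchange term was included by Collot, Danesi, de Suzzoni and Malézé [7] in dimension at least four, and by Nguyen and You [23] in dimension at least three, in both cases under a smallness assumption. All these results require the linear response to be invertible on $L^2_{t,x}$, which is the Penrose condition.

Neither assumption is available for a ferromagnet. The state exists only because exchange is strong. Moreover, rotating the magnetisation gives other steady states, and this forces the dispersion function to vanish at the origin.

A related failure of the Penrose condition occurs for Coulomb forces. See [22, 4] for the linearised Hartree equation, and [16, 26] for nonlinear results on the Vlasov–Poisson system. Stability in the presence of a broken symmetry is known for the Gross–Pitaevskii equation [12], where there is no thermal background. We know of no earlier asymptotic stability result for a ferromagnetic Hartree–Fock gas.

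### 1.3. Main result

We write $\|Q\|_{\mathfrak S^{s,p}}=\|\langle D\rangle^sQ\langle D\rangle^s\|_{\mathfrak S^p}$, where $\mathfrak S^p$ is the Schatten class, and $r=R_\gamma-R_{\gamma_{\rm eq}}$. A solution of (1.1) is a family $\gamma(t)=\mathcal U(t)\gamma_0\mathcal U(t)^*$, where $\mathcal U$ is the propagator of $H+W$ and $W=UJ(r)\in L^1_{\rm loc}H^s$.

**Theorem 1.1.** *Let $U,\beta>0$, let $\gamma_{\rm eq}$ be any ferromagnetic steady state as above, and let $s\ge33$ be an integer. There is $\varepsilon_0>0$ with the following property. If $Q_0$ is self-adjoint and $\varepsilon:=\|Q_0\|_{\mathfrak S^{s,1}}\le\varepsilon_0$, then (1.1) with $\gamma_0=\gamma_{\rm eq}+Q_0$ has a unique global solution. It satisfies*

$$
\|r_{\uparrow\uparrow}\|_{L^2_tH^s_x}+\|r_{\downarrow\downarrow}\|_{L^2_tH^s_x}+\|r_{\downarrow\uparrow}\|_{L^2_tL^6_x}\lesssim\varepsilon,\qquad \lim_{t\to\pm\infty}\|r(t)\|_{L^\infty}=0 .
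$$

*Moreover, there are $Q_\pm\in\mathfrak S^{s,3}$ such that*

$$
\lim_{t\to\pm\infty}\big\|\gamma(t)-\gamma_{\rm eq}-e^{-itH}Q_\pm e^{itH}\big\|_{\mathfrak S^{s,3}}=0. \tag{1.2}
$$

The transverse magnetisation $r_{\downarrow\uparrow}$ cannot be placed in the same space as the two densities.

**Corollary 1.2.** *In Theorem 1.1, assume that $\int (R_{Q_0})_{\downarrow\uparrow}\,dx\neq0$. Then $r_{\downarrow\uparrow}\notin L^p((0,\infty);L^2_x)$ for all $1\le p<\infty$. In particular, its $L^2$ norm has no algebraic decay rate.*

**Remark 1.3.** No spatial weight is imposed on $Q_0$. The Schatten exponent $3$ in (1.2) is the one obtained for Penrose-stable scalar gases in [5, 14]. We have not tried to optimise $s$. The number $\varepsilon_0$ depends on the steady state, and zero temperature is not covered.

### 1.4. Set-up, strategy of the proof, comparison with literature

#### 1.4.1. Set-up

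We factorise $\gamma$ as in the random field formulation of [9, 8], with signs added so that $Q_0$ may be indefinite. Write $Q_0=\sum_j\mathfrak s_j|u_j\rangle\langle u_j|$, with $\mathfrak s_j=\pm1$ and $\sum\|u_j\|_{H^s}^2=\varepsilon$. Let

$$
\mathfrak h=L^2(\mathbb R^3\times\{\uparrow,\downarrow\})\oplus\ell^2(\mathbb N),\qquad \mathfrak s=\mathrm{Id}\oplus\operatorname{diag}(\mathfrak s_j).
$$

A *field* is a function of $(t,x)$ with values in $\mathbb C^2\otimes\mathfrak h$. At fixed time we identify it with an integral operator from $\mathfrak h$ to $L^2(\mathbb R^3;\mathbb C^2)$. Its $L^2_x$ norm is then the Hilbert–Schmidt norm. The background field has components

$$
Y_{\xi,\sigma}=(2\pi)^{-3/2}g_\sigma(\xi)^{1/2}e^{i\xi\cdot x-ite_\sigma(\xi)}\mathbf e_\sigma,\qquad Y_j=0,
$$

so that $YY^*=\gamma_{\rm eq}$. Let $\Phi_0=0\oplus(u_j)_j$, $S(t)=e^{-itH}$ and

$$
GF(t)=-i\int_{-\infty}^tS(t-t')F(t')\,dt' .
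$$

Given a Hermitian potential $W$, define

$$
\Phi=\mathbf 1_{t\ge0}S(t)\Phi_0+G\big(W(Y+\Phi)\big),\qquad Q=(Y+\Phi)\mathfrak s(Y+\Phi)^*-\gamma_{\rm eq}. \tag{1.3}
$$

We split $Q=Q^{\rm lin}+Q^{\rm nl}$, where $Q^{\rm lin}=G(WY)Y^*+Y\,G(WY)^*$. The moments of an operator are

$$
M_\alpha(Q)(x)=(D_x-D_y)^\alpha Q(x,y)\big|_{y=x}.
$$

Those of $Q$, $Q^{\rm lin}$ and $Q^{\rm nl}$ are denoted by $M_\alpha$, $M_\alpha^{\rm lin}$ and $M_\alpha^{\rm nl}$. Solving (1.1) for $t\ge0$ means finding $W$, vanishing for $t<0$, such that

$$
W=UJ(M_0^{\rm lin}+M_0^{\rm nl}). \tag{1.4}
$$

#### 1.4.2. Strategy of the proof

*Spin waves.* The inverse of the linear part of (1.4) has a single singularity. It describes waves with frequency $\Omega(q)\sim\kappa|q|^2$ and damping rate $\Gamma(q)\approx|q|e^{-\beta b^2/4|q|^2}$. We therefore write $W=V+\Psi$, where $V\in L^2_tH^s_x$ and $\Psi$ is a spin wave. Strichartz estimates alone do not make $\Psi$ a perturbative potential.

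*Moments.* A wave of momentum $q$ resonates only with particles of momentum at least about $b/2|q|$. The moment hierarchy accordingly splits the source of $\Psi$ into local products and a remainder carrying a factor $|q|^s$. Conservation of spin gives one derivative on the products, which is exactly what is needed.

*Resonances.* The remainder is controlled by a bilinear estimate that loses powers of $\log(1/\Gamma)\approx|q|^{-2}$. The factor $|q|^s$ absorbs this loss.

*Thermal particles.* The long lifetime of a wave is matched by the Gaussian rarity of the particles that damp it. Schatten estimates turn this balance into a gain.

*Comparison.* Taking the potential as the unknown follows [21]. From [8] we use the separate treatment of the first iterate, the half-derivative gain (4.7), and the observation that real potentials produce a low-frequency cancellation. The splitting of Section 6.2 is a normal form in the sense of Shatah [24]. The estimate of Section 5 is related to the convolution estimates for three hypersurfaces in [1, 2]. Its extension to general fields uses the logarithmic interpolation idea of [13].

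### 1.5. Organization

Section 2 defines the function spaces. Section 3 deduces Theorem 1.1 from a linear and a nonlinear proposition. The first is proved in Section 4, and the second in Sections 5 and 6. Section 7 proves Corollary 1.2. The standard tools are stated in Appendix A.

## 2. Notations

Constants may depend on $U,\beta,\mu,s$. Indices $\alpha,\alpha'$ are spatial multi-indices.

**Notation 2.1 (Fourier transform).** We set $\hat F(\omega,q)=\int e^{i\omega t-iq\cdot x}F\,dt\,dx$, and $\mathcal F_x$ is the spatial transform. For fields, $\langle\cdot,\cdot\rangle$ is the scalar product in all variables, including time. In Lebesgue norms of fields, the norm of $\mathbb C^2\otimes\mathfrak h$ is taken first.

**Notation 2.2 (Norms of fields).** The norm $\|X\|_{\mathsf V^k}$ is the supremum norm plus the $2$-variation of the right-continuous path $S(-t)X(t)$ in $H^k$. We also set

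$$
\|F\|_{\mathsf N^k}=\sum_{|\alpha|\le k}\sup_{\|v\|_{\mathsf V^0}\le1}|\langle v,\partial^\alpha F\rangle|,\qquad \|X\|_{\mathsf L^k}=\sum_{|\alpha|\le k}\|\partial^\alpha X\|_{L^4_t(L^3_x+L^4_x)} .
$$

The *modulation* of $X$ is the time frequency of $S(-t)X(t)$. Fix $\delta=10^{-3}$. A smooth cutoff gives $X=X^{\rm lo}+X^{\rm hi}$, with modulations at most $\delta b$ and at least $\delta b/2$ respectively. By Appendix A,

$$
\|X\|_{L^4L^3}+\|X^{\rm lo}\|_{\mathsf V^0}+\|X^{\rm hi}\|_{L^2_{t,x}}\lesssim\|X\|_{\mathsf V^0},\qquad \|GF\|_{\mathsf V^k}\lesssim\|F\|_{\mathsf N^k}. \tag{2.1}
$$

**Notation 2.3 (Frequency regions).** Proposition 4.2 provides smooth radial functions near $q=0$ such that

$$
\Omega(q)=\kappa|q|^2+O(|q|^4),\quad\kappa>0,\qquad \Gamma(q)\approx|q|e^{-\beta b^2/4|q|^2}. \tag{2.2}
$$

We fix $q_0<1/2$ small, with $q_0+3q_0^2\le\delta b/2$, and set

$$
\mathcal O=\{|\omega|<q_0,\ 0<|q|<q_0\},\qquad \mathcal P=\mathcal O\cap\{|\omega|<2\kappa|q|^2\},\qquad d=|\omega-\Omega|+\Gamma .
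$$

Then

$$
d\gtrsim|q|^2\ \text{ on }\mathcal O\setminus\mathcal P,\qquad \int_{-1}^1\frac{d\omega}{d(\omega,q)}\lesssim|q|^{-2}. \tag{2.3}
$$

The real smooth cutoff $\eta_0$ equals $1$ on $\mathcal O$. It is supported where $|q|\le1$ and $|\omega|+3|q|^2\le b/2$.

For $L>0$, let $\psi^L$ be obtained from $\psi$ by a fixed smooth cutoff in $2L|q|/b$, equal to $0$ below $1-4\delta$ and to $1$ above $1-3\delta$. On its support in $\mathcal O$,

$$
\Gamma(q)\gtrsim e^{-1.01\beta L^2}. \tag{2.4}
$$

**Notation 2.4 (Norms of spin waves).** For $\hat\psi\in C_c^\infty(\mathcal O)$, let

$$
\|\psi\|_{\mathcal M_0}=\|\psi\|_{L^\infty L^2\cap L^2L^6}+\sup_Le^{-0.51\beta L^2}\|\psi^L\|_{L^2_{t,x}}+\sup_{\|u\|_{\mathsf V^0},\|v\|_{\mathsf V^0}\le1}|\langle u_\downarrow,\psi v_\uparrow\rangle|,
$$

$$
\|\psi\|_{\mathcal M_1}=\|\psi\|_{\mathcal M_0}+\sup_L\Big(e^{-0.01\beta L^2}\|\psi^L\|_{L^2L^3}+e^{-0.51\beta L^2}\|\psi^L\|_{L^1L^3}\Big).
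$$

The spaces $\mathcal M_0$ and $\mathcal M_1$ are the completions. The last term in the $\mathcal M_0$ norm is called the *absorption norm*. The space $\mathcal H^k$ consists of the functions with spectrum in $\mathcal P$ and

$$
\|\psi\|_{\mathcal H^k}=\big\||q|^{-k}d^{1/2}\hat\psi\big\|_{L^2}<\infty .
$$

We put $\mathcal M=\mathcal M_1+\mathcal H^{s-10}$. Proposition 5.1 shows that $\mathcal M\subset\mathcal M_0$. An off-diagonal matrix $\Psi$ belongs to one of these spaces if $\Psi_{\downarrow\uparrow}$ and $\overline{\Psi_{\uparrow\downarrow}}$ do.

These norms are translation invariant, so smooth Fourier multipliers, and in particular derivatives, act boundedly. By Bernstein's inequality, $\mathcal M_0\subset L^4(L^3\cap L^\infty)$.

Finally, if $u,v$ have modulation at most $\delta b$ and one of them has spatial frequency at most $L$, then

$$
\langle u,\Psi v\rangle=\langle u,\Psi^Lv\rangle. \tag{2.5}
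$$

Indeed, a frequency $(\omega,q)$ of $\Psi$ contributes only if $b\le2\delta b+|\omega|+|q|^2+2L|q|$.

## 3. Proof of the main Theorem 1.1

The unknown is a triple of Hermitian potentials

$$
w=(V,\Psi_1,\Psi_2)\in\mathcal W:=L^2H^s\times\mathcal M_1\times\mathcal H^{s-10},\qquad \Psi=\Psi_1+\Psi_2,\quad W=V+\Psi .
$$

We call $w$ *regular* if $V$ is Schwartz and the $\hat\Psi_j$ are smooth with compact support in $\mathcal O$. Regular triples are dense.

A *source* is a Hermitian matrix $N\in L^2H^s$ together with a decomposition

$$
\hat N_{\downarrow\uparrow}=\hat F^0+q\cdot\hat F^1+\omega\hat F^2+\hat F^3\quad\text{on }\mathcal O. \tag{3.1}
$$

Its norm is

$$
\|N\|_{L^2H^s}+\|F^0\|_{L^1L^{12/11}}+\|(F^1,F^2)\|_{L^1L^{3/2}}+\big\||q|^{-2}\hat F^3\big\|_{L^2(\mathcal O)}+\big\||q|^{10-s}d^{-1/2}\hat F^3\big\|_{L^2(\mathcal P)} .
$$

**Proposition 3.1 (Linear bounds).**

1. *For $|\alpha|\le s-1$, the diagonal entries of $M_\alpha^{\rm lin}$ are $O(\|w\|_{\mathcal W})$ in $L^2_{t,x}$. Its off-diagonal entries are $O(\|w\|_{\mathcal W})$ in $L^2L^6$.*
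2. *There is a bounded linear map from sources to $\mathcal W$ such that $W=UJ(M_0^{\rm lin}+N)$. If $N$ vanishes for $t<0$, so does $W$.*

**Proposition 3.2 (Nonlinear bounds).** *Let $\rho$ be small. For regular $w$ with $\|w\|_{\mathcal W}+\varepsilon^{1/2}\le\rho$, and for $|\alpha|\le s$,*

$$
\|M_\alpha^{\rm nl}\|_{L^2H^{s-|\alpha|}}+\big\||q|^{10}d^{-1/2}(\hat M_\alpha^{\rm nl})_{\downarrow\uparrow}\big\|_{L^2(\mathcal P)}\lesssim\rho^2, \tag{3.2}
$$

$$
\sup_t\|\langle D\rangle^s\Phi(t)\|_{\mathfrak S^3}\lesssim\rho. \tag{3.3}
$$

*In these norms, $M_\alpha^{\rm nl}$ and $\Phi$ are Lipschitz in $w$, with constants $O(\rho)$ and $O(1)$ respectively.*

**Proof of Theorem 1.1.** Complex conjugation reverses time, so it suffices to treat $t\ge0$.

**Step 1.** *Extension by density.* The maps of Proposition 3.2 extend to a ball of $\mathcal W$. For regular $w$, the path $\langle D\rangle^sS(-t)\Phi(t)$ tends to $0$ at $-\infty$ and converges at $+\infty$ in $\mathfrak S^3$. Both properties survive uniform limits, and so does Duhamel's formula on bounded intervals. If $W$ vanishes for $t<0$, this path is constant for $t<0$, hence zero. In that case $\gamma_{\rm eq}+Q$ is, for $t\ge 0$, the evolution of $\gamma_0$ under $H+W$.

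**Step 2.** *The moment hierarchy.* Let $F_\alpha=M_\alpha([W,Q])_{\downarrow\uparrow}$. By Leibniz's rule, $F_\alpha$ is a sum of products of a derivative of $W$ and a moment of $Q$, of total order $|\alpha|$. In each product one entry is diagonal and the other is off-diagonal. For $|\alpha|\le s-1$ the former lies in $L^2_{t,x}$ and the latter in $L^2L^6$. Hence

$$
\|F_\alpha\|_{L^1L^{3/2}}\lesssim\rho^2. \tag{3.4}
$$

We have $i\partial_tQ^{\rm nl}=[H,Q^{\rm nl}]+[W,Q]+i\delta_{t=0}Q_0$. For the $\downarrow\uparrow$ entries this gives

$$
(\omega-b)\hat M_\alpha^{\rm nl}=\sum_{j=1}^3q_j\hat M_{\alpha+1_j}^{\rm nl}+\hat F_\alpha+i\mathcal F_xM_\alpha(Q_0),
$$

where $1_j$ is the $j$-th unit multi-index. Iterating, with $c_\alpha=|\alpha|!/\alpha!$, we obtain on $\mathcal O$

$$
\hat M_0^{\rm nl}=\sum_{|\alpha|<s}\frac{c_\alpha q^\alpha\big(\hat F_\alpha+i\mathcal F_xM_\alpha(Q_0)\big)}{(\omega-b)^{|\alpha|+1}}+\sum_{|\alpha|=s}\frac{c_\alpha q^\alpha\hat M_\alpha^{\rm nl}}{(\omega-b)^s}. \tag{3.5}
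$$

The term $F_0=[W,M_0]_{\downarrow\uparrow}$ has no factor $q$. It vanishes for a true solution, because $J(r)$ commutes with $r$, so we subtract its leading contribution. Let $\theta\in C_c^\infty(\mathbb R^3)$ equal $1$ for $|q|\le q_0$, and let $\mathcal K$ be the multiplier

$$
-\frac{\theta(q)}{b(1-i\omega)} .
$$

It is causal and maps $L^1L^{3/2}$ to $L^2H^s$. Let $\mathfrak e$ be the Hermitian off-diagonal matrix with $\mathfrak e_{\downarrow\uparrow}=\mathcal KF_0$, and put $N=M_0^{\rm nl}-\mathfrak e$.

After multiplication by $\eta_0$, (3.5) yields a decomposition (3.1), as follows.

- We take $\hat F^0=i\eta_0(\omega-b)^{-1}\mathcal F_x(R_{Q_0})_{\downarrow\uparrow}$.
- The terms with $0<|\alpha|<s$ form $q\cdot\hat F^1$.
- The coefficient of $\hat F_0$ now vanishes at $\omega=0$, which gives $\omega\hat F^2$.
- The last sum is $\hat F^3$.

Since $\|M_\alpha(Q_0)\|_{L^1}\lesssim\varepsilon$, the bounds (3.2) and (3.4) show that this source has norm $O(\rho^2)$. Its Lipschitz constant in $w$ is $O(\rho)$.

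**Step 3.** *The fixed point.* Compose $w\mapsto N$ with the map of Proposition 3.1. On the closed subspace where $W$ vanishes for $t<0$, this is a contraction of a ball of radius $O(\varepsilon)$. At its fixed point, $W=UJ(M_0-\mathfrak e)$. Thus $W$ commutes with $M_0-\mathfrak e$, and

$$
\mathfrak e_{\downarrow\uparrow}=\mathcal K\big((W_{\downarrow\downarrow}-W_{\uparrow\uparrow})\mathfrak e_{\downarrow\uparrow}\big).
$$

It follows that $\|\mathfrak e\|_{L^2H^s}\lesssim\varepsilon\|\mathfrak e\|_{L^2H^s}$, so $\mathfrak e=0$. This proves (1.4), and the space-time bounds on $r$ follow since $J$ is invertible.

For any solution, $\Phi$ belongs to $C([0,\infty);H^s)$ and solves a semilinear Schrödinger equation. Its nonlinearity is locally Lipschitz on $H^s$, because $H^s$ is an algebra and all derivatives of $Y$ are bounded. This gives uniqueness.

**Step 4.** *Scattering.* The operator $\langle D\rangle^sS(-t)Y(t)$ is bounded and independent of $t$. Step 1 and (1.3) therefore give (1.2). Finally, $\|R_Q\|_{L^\infty}\lesssim\|Q\|_{\mathfrak S^{s,3}}$. Approximating $Q_+$ by finite-rank operators with Schwartz kernels and using the dispersive estimate, we get $\|r(t)\|_{L^\infty}\to0$. ∎

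## 4. Linear analysis

### 4.1. Linear response of the equilibrium

For a Schwartz function $k$, let

$$
I_k(y,q)=\int\frac{k(\xi)\,d\xi}{y-2\xi\cdot q+i0}=-i\int_0^\infty e^{ity}\hat k(2tq)\,dt .
$$

**Lemma 4.1.** *The function $I_k$ is smooth away from $(0,0)$. With constants controlled by Schwartz seminorms of $k$,*

$$
|I_k|\lesssim(|y|+|q|)^{-1},\qquad|\nabla_{y,q}^jI_k|\lesssim|q|^{-1-j}.
$$

**Proof.** The second bound follows from the time integral. The identity $yI_k=\int k+2q\cdot I_{\xi k}$ then gives the first. Iterating this identity $n$ times leaves a remainder with a factor of degree $n$ in $q$. For $y\ne0$, that remainder is $C^{n-2}$ across $q=0$. ∎

From $i\partial_tQ^{\rm lin}=[H,Q^{\rm lin}]+[W,\gamma_{\rm eq}]$ we find

$$
(\hat M_\alpha^{\rm lin})_{\sigma'\sigma}=\frac{\hat W_{\sigma'\sigma}}{(2\pi)^3}\int\frac{(2\xi+q)^\alpha\,\big(g_\sigma(\xi)-g_{\sigma'}(\xi+q)\big)}{\omega+e_\sigma(\xi)-e_{\sigma'}(\xi+q)+i0}\,d\xi. \tag{4.1}
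$$

For $\alpha=0$, denote this multiplier by $-\chi_{\sigma'\sigma}$. With $y=\omega-\mu_\sigma+\mu_{\sigma'}$,

$$
(2\pi)^3\chi_{\sigma'\sigma}=I_{g_{\sigma'}}(y+|q|^2,q)-I_{g_\sigma}(y-|q|^2,q). \tag{4.2}
$$

The longitudinal and transverse dispersion functions are

$$
\mathcal D_\parallel=1-U^2\chi_{\uparrow\uparrow}\chi_{\downarrow\downarrow},\qquad\mathcal D=1-U\chi_{\downarrow\uparrow}.
$$

**Proposition 4.2.** *The functions $\chi_{\sigma\sigma}$ and $1/\mathcal D_\parallel$ are bounded, and $1/\mathcal D$ is bounded outside each neighbourhood of the origin. For $q\neq0$, both inverses extend to bounded holomorphic functions on $\operatorname{Im}\omega>0$. There are smooth radial functions $\Omega,\Gamma$ satisfying (2.2), and a smooth $a(q)>0$, such that near the origin*

$$
|\mathcal D|\approx d,\qquad\frac1{\mathcal D}=\frac{-1}{a\,(\omega-\Omega+i\Gamma)}+O(1)+O\Big(\frac{|q|^s}{d}\Big). \tag{4.3}
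$$

**Proof.** **Step 1.** *Two formulas.* Integration over the resonant plane in (4.1) gives

$$
\operatorname{Im}\chi_{\sigma'\sigma}=\frac1{16\pi|q|}\int_{e_*}^{e_*+\omega}f(e)\,de,\qquad e_*=\frac{(y-|q|^2)^2}{4|q|^2}-\mu_\sigma. \tag{4.4}
$$

This has the sign of $\omega$. At $\omega=0$, write the difference quotient of $f$ as an average of $f'$ and complete the square in $\xi$. The result is

$$
\chi_{\sigma'\sigma}(0,q)=\int_0^1\mathfrak n'\big((1-\vartheta)\mu_\sigma+\vartheta\mu_{\sigma'}-\vartheta(1-\vartheta)|q|^2\big)\,d\vartheta. \tag{4.5}
$$

**Step 2.** *Static stability.* Up to positive constants, $\mathfrak n'(a)$ equals both

$$
\int_0^\infty e^{-1/2}f(e-a)\,de\qquad\text{and}\qquad\int_0^\infty e^{1/2}(-f')(e-a)\,de,
$$

where $e$ is the energy variable. The first expression shows that $\mathfrak n''>0$. The second is a convolution of log-concave functions, so $\mathfrak n'$ is log-concave by Prékopa's theorem. Since $b=U(n_\uparrow-n_\downarrow)$,

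$$
\frac1U=\int_0^1\mathfrak n'(\mu_\uparrow-\vartheta b)\,d\vartheta\ge\int_0^1\mathfrak n'(\mu_\uparrow)^{1-\vartheta}\mathfrak n'(\mu_\downarrow)^\vartheta\,d\vartheta>\sqrt{\mathfrak n'(\mu_\uparrow)\mathfrak n'(\mu_\downarrow)} .
$$

By (4.5), $\inf_q\mathcal D_\parallel(0,q)>0$, and $\mathcal D(0,q)>0$ for $q\ne0$.

By (4.4), for real $\omega\neq0$ the number $\mathcal D$ is not real, and $\chi_{\uparrow\uparrow}\chi_{\downarrow\downarrow}$ is not positive. So for $q\ne0$ both dispersion functions avoid $(-\infty,0]$ on the real axis. They tend to $1$ at infinity in the closed upper half-plane. By the argument principle they have no zero there.

**Step 3.** *Uniformity.* Let $h_\sigma(z)=\int g_\sigma(\xi)(z-\xi_1+i0)^{-1}d\xi$. Then

$$
(2\pi)^3\chi_{\sigma\sigma}=\frac12\int_{-1/2}^{1/2}h_\sigma'(z+\vartheta|q|)\,d\vartheta,\qquad z=\frac{\omega}{2|q|}.
$$

This is continuous in $(z,|q|)\in\mathbb R\times[0,\infty)$ and vanishes at infinity. At $|q|=0$ its imaginary part still has the sign of $z$. Step 2 and compactness give $\inf|\mathcal D_\parallel|>0$.

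Suppose now that $\mathcal D\to0$ along a sequence. By (4.2) and Step 2, we may assume that $q\to0$ and $\omega\to\omega_*\in\mathbb R$. If $\omega_*\ne b$, the limit is $\mathcal D(\omega_*,0)=\omega_*/(\omega_*-b)$, so $\omega_*=0$. If $\omega_*=b$, there are two cases along a subsequence.

- If $(\omega-b)/|q|$ stays bounded, then $|\chi_{\downarrow\uparrow}|\gtrsim1/|q|$ by (4.4).
- If it diverges, then $(b-\omega)\chi_{\downarrow\uparrow}\to n_\uparrow-n_\downarrow$ by the identity in the proof of Lemma 4.1.

In both cases $|\mathcal D|\to\infty$, a contradiction.

**Step 4.** *The origin.* By Lemma 4.1, $\mathcal D$ is smooth there, with $\partial_\omega\mathcal D(0,0)=-1/b$. Let $\Omega(q)$ be the zero of $\operatorname{Re}\mathcal D(\cdot,q)$ given by the implicit function theorem. Formula (4.5) gives the expansion in (2.2), with

$$
\kappa=bU\int_0^1\vartheta(1-\vartheta)\,\mathfrak n''(\mu_\uparrow-\vartheta b)\,d\vartheta>0 .
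$$

Set $a=-\partial_\omega\operatorname{Re}\mathcal D(\Omega,q)$ and $\Gamma=-a^{-1}\operatorname{Im}\mathcal D(\Omega,q)$. At $\omega=\Omega$ we have $e_*=b^2/4|q|^2+O(1)$, so (4.4) gives the size of $\Gamma$. It also shows that $\partial_\omega\operatorname{Im}\mathcal D=O(|q|^s)$. Hence

$$
\mathcal D=-a(\omega-\Omega+i\Gamma)+O\big(|\omega-\Omega|^2+|q|^s|\omega-\Omega|\big),
$$

which implies (4.3). ∎

### 4.2. Free evolution of spin waves

**Lemma 4.3.** *Let $F$ have spectrum in $\overline{\mathcal O}$, and let $\hat\psi=\hat F/(\omega-\Omega+i\Gamma)$. Then*

$$
\|\psi\|_{\mathcal M_1}\lesssim\|F\|_{L^1L^{12/11}},\qquad\|\nabla\psi\|_{\mathcal M_1}\lesssim\|F\|_{L^1L^{3/2}} .
$$

**Proof.** Let $\mathcal E(t)=\mathbf 1_{t\ge0}\,e^{-t(i\Omega+\Gamma)(D)}\theta(D)$, where $\theta$ is a real smooth cutoff to $|q|\le2q_0$, equal to $1$ for $|q|\le q_0$. By density and Minkowski's inequality, it suffices to estimate $\mathcal E(t)u$ for $u\in L^{12/11}$ and $\nabla\mathcal E(t)u$ for $u\in L^{3/2}$.

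Since $\Gamma$ is smooth and nonnegative, $|\nabla\Gamma|^2\lesssim\Gamma$. Hence $|\partial_q^\alpha e^{-t\Gamma}|\lesssim\langle t\rangle^{|\alpha|/2}$. As $\Omega$ is uniformly convex, integration by parts outside the region $|x-t\nabla\Omega|\le t^{1/2}$ gives

$$
\|\mathcal E(t)\|_{L^1\to L^\infty}\lesssim\langle t\rangle^{-3/2}.
$$

To obtain Strichartz estimates, let $\mathfrak m(dy)=dy/(\pi(1+y^2))$, and define on $L^2(\mathfrak m;L^2_x)$

$$
\mathcal T(t)u=\theta(D)\int e^{-it(\Omega+y\Gamma)(D)}u(y)\,\mathfrak m(dy).
$$

Then $\mathcal T(t)\mathcal T(t')^*=\theta(D)\mathcal E(t-t')$ for $t\ge t'$. For $u$ independent of $y$ and $t\ge0$, $\mathcal T(t)u=\mathcal E(t)u$. The Keel–Tao theorem [18] gives $\mathcal E:L^2\to L^\infty L^2\cap L^2L^6$.

Let $\Pi$ be a multiplier bounded on $L^1$, on whose support $\Gamma\ge\Gamma_*$. Interpolation gives

$$
\|\Pi\mathcal E(t)\|_{L^{3/2}\to L^3}\lesssim\langle t\rangle^{-1/2}e^{-2t\Gamma_*/3},\qquad\|\Pi\mathcal E(t)\|_{L^2\to L^2}\lesssim e^{-t\Gamma_*}. \tag{4.6}
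$$

With (2.4) and Bernstein's inequality, this bounds all three terms involving $\psi^L$.

It remains to estimate the absorption norm. By (2.1), it is controlled by the norm of $L^1L^\infty+L^2L^3$. In the first case, $\|\mathcal E(t)u\|_{L^\infty}\lesssim\langle t\rangle^{-5/4}\|u\|_{L^{12/11}}$, which is integrable. In the second, let $u_\lambda$ be the dyadic pieces of $u$. For $|q|\approx\lambda$ we have $\log(1/\Gamma)\lesssim\lambda^{-2}$. So (4.6) and the Littlewood–Paley inequalities give

$$
\|\nabla\mathcal E u\|_{L^2L^3}^2\lesssim\sum_\lambda\lambda^2\lambda^{-2}\|u_\lambda\|_{L^{3/2}}^2\lesssim\|u\|_{L^{3/2}}^2 .\qquad∎
$$

**Proof of Proposition 3.1.** (1) Treat the two terms of (4.1) separately, shifting $\xi$ in the second. Lemma 4.1 bounds the multiplier by $\langle q\rangle^{|\alpha|}/|q|$. On the diagonal, the numerator is $O(|q|)$ in the Schwartz class for $|q|\le1$, which removes the singularity. Off the diagonal, the contribution of $V$ lies in $L^2\dot H^1\subset L^2L^6$. That of $\Psi$ lies in $L^2L^6$ because the multiplier is smooth near $\overline{\mathcal O}$.

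(2) The diagonal equations form a $2\times2$ system with bounded coefficients and determinant $\mathcal D_\parallel$. Their solution goes into $V$. The remaining equation is

$$
\hat W_{\downarrow\uparrow}=-U\hat N_{\downarrow\uparrow}/\mathcal D .
$$

Let $\eta$ be a smooth cutoff supported in $\{|\omega|,|q|<q_0\}$ and equal to $1$ near the origin. The part containing $1-\eta$ goes into $V$. In the other part we insert (3.1).

Write $\omega=(\omega-\Omega)+\Omega$. The function $(\omega-\Omega)/\mathcal D$ is bounded, and $\Omega$ is the scalar product of $q$ with a smooth function. Thus, up to a contribution to $V$, the term $F^2$ can be included in $F^1$.

Apply (4.3) to $\hat F=\eta(\hat F^0+q\cdot\hat F^1)$. By Lemma 4.3, the pole gives an element of $\mathcal M_1$. The $O(1)$ error goes into $V$. By (2.3), the last error goes into $V$ outside $\mathcal P$. On $\mathcal P$, its squared $\mathcal H^{s-10}$ norm is at most a constant times

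$$
\int_{|q|<q_0}|q|^{18}\sup_\omega|\hat F|^2\,dq\lesssim\|F\|_{L^1L^2}^2 .
$$

By the definition of the source norm, $\eta\hat F^3/\mathcal D$ goes into $V$ outside $\mathcal P$ and into $\mathcal H^{s-10}$ on $\mathcal P$. Causality follows from the holomorphic extensions in Proposition 4.2, for almost every $q$. ∎

### 4.3. Perturbation induced by a potential

For a matrix function $\Theta$ and a symbol $k(\xi,q)$, let $[k\Theta]Y$ be the field with components $(k(\xi,D)\Theta)Y_{\xi,\sigma}$. Symbols may also depend on $\sigma$.

**Lemma 4.4.** *For any interval $I$,*

$$
\Big\|\int_IS(-t)[k\Theta]Y\,dt\Big\|_{L^2_x}^2\lesssim\int_I\!\int\frac{|\mathcal F_x\Theta|^2}{|q|}\Big(\sup_y\int_{\xi\cdot q=y}|k|^2e^{-\beta|\xi|^2}dS(\xi)\Big)dq\,dt, \tag{4.7}
$$

$$
\Big\|\int_IS(-t)\Theta S(t)\,dt\;\mathbf 1_{|D|\le L}\Big\|_{\mathfrak S^2}\lesssim L\|\Theta\|_{L^2(I;\dot H^{-1/2})}. \tag{4.8}
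$$

*If $k$ does not depend on $q$, then*

$$
\|G([k\Theta]Y)\|_{L^4_{t,x}}\lesssim\sup_\xi\big(\langle\xi\rangle^2e^{-\beta|\xi|^2/2}|k|\big)\,\|\Theta\|_{L^2_{t,x}}, \tag{4.9}
$$

*and the same holds for $G^*$.*

**Proof.** At frequency $\xi+q$, the time integrals in (4.7) and (4.8) evaluate the time Fourier transform of $\mathbf 1_I\mathcal F_x\Theta(\cdot,q)$ at $2\xi\cdot q+|q|^2+\text{const}$. Plancherel's theorem in the variable $2\xi\cdot q$ gives both bounds.

By Galilean invariance, $|e^{it\Delta}(e^{i\xi\cdot x}u)|(x)=|e^{it\Delta}u|(x-2t\xi)$. Young's inequality gives

$$
\Big\|\int\langle\xi\rangle^{-4}|e^{it\Delta}u|^2(x-2t\xi)\,d\xi\Big\|_{L^2_x}^{1/2}\lesssim|t|^{-3/4}\|u\|_{L^2}.
$$

Convolution with $|t|^{-3/4}$ maps $L^2_t$ to $L^4_t$, which proves (4.9). ∎

The right side of (4.7) is additive in $I$. It therefore also bounds the squared $\mathsf V^0$ norms of $G([k\Theta]Y)$ and $G^*([k\Theta]Y)$.

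## 5. Study of the resonant quadratic term

**Proposition 5.1.** *The space $\mathcal H^{10}$ embeds continuously in $\mathcal M_0$.*

The main point is the absorption norm. Fix a dyadic $\lambda\lesssim q_0$. For $u,v\in L^2(\mathbb R^3_p;\mathfrak h)$, regarded as Fourier transforms of initial data, let

$$
\mathfrak B(t)(u,v)(q)=\mathbf 1_{|q|\approx\lambda}\int e^{-it(2p\cdot q+|q|^2+b-\Omega(q))}\big(v(p),u(p+q)\big)_{\mathfrak h}\,dp .
$$

Up to a phase, this is the Fourier transform of the product of two free waves $\tilde u,\tilde v$. By Bernstein's inequality,

$$
\|\mathfrak B(t)(u,v)\|_{L^2_q}\lesssim\min\big(\|\tilde u\|_{L^3}\|\tilde v\|_{L^3},\ \|\tilde u\|_{L^6}\|v\|_{L^2},\ \|u\|_{L^2}\|\tilde v\|_{L^6}\big). \tag{5.1}
$$

**Lemma 5.2.** *For $|\tau|\le b/2$, the time Fourier transform satisfies $\|\hat{\mathfrak B}(\tau)(u,v)\|_{L^2_q}\lesssim\|u\|_{L^2}\|v\|_{L^2}$.*

**Proof.** By orthogonality, we may assume that $u,v$ are supported in cubes of side $\lambda$ at distance $O(\lambda)$. Write $c(|q|^2)=b-\tau-\Omega(q)$, so that $c$ is smooth and $c\ge b/4$. Cauchy–Schwarz on the plane $2p\cdot q+|q|^2+c=0$ gives

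$$
\|\hat{\mathfrak B}(\tau)(u,v)\|^2\lesssim\iint|u(p+k)|^2|v(p)|^2K(p,k)\,dp\,dk,
$$

$$
K(p,k)=\int_{|q|\approx\lambda}\delta_0(2p\cdot q+|q|^2+c)\,\delta_0(2k\cdot q-2|q|^2)\,dq,
$$

where $\delta_0$ is the Dirac mass and $|k|\lesssim\lambda$.

Let $p_\parallel=p\cdot k/|k|$, and let $p_\perp$ be the length of the component of $p$ orthogonal to $k$. We may assume $p_\perp>0$. We use polar coordinates, $y=|q|^2$, and the identity

$$
\int_{\mathbb S^2}\delta_0(p\cdot e-a_1)\,\delta_0(k\cdot e-a_2)\,de=2\big(|p\wedge k|^2-|a_2p-a_1k|^2\big)^{-1/2},
$$

where the right side is zero if the bracket is negative. This gives

$$
K=\frac14\int_{y\approx\lambda^2,\ \mathsf P>0}\frac{dy}{\sqrt{\mathsf P(y)}},\qquad\mathsf P=p_\perp^2y(|k|^2-y)-\ell^2,\qquad\ell=yp_\parallel+\frac{|k|}2\big(c(y)+y\big).
$$

Suppose $\mathsf P(y_0)>0$, and set $\Upsilon=p_\perp+|\ell'(y_0)|$. Then $|k|\approx\lambda$ and $|\ell(y_0)|\lesssim\lambda^2p_\perp$. Since

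$$
\ell-y\ell'=\tfrac12|k|(c-yc')\gtrsim\lambda,
$$

we get $\Upsilon\gtrsim1/\lambda$. Also $\ell''=O(\lambda)$. On the whole interval $y\approx\lambda^2$, it follows that $\ell'=\ell'(y_0)+O(\lambda^3)$ and $\ell=O(\lambda^2\Upsilon)$. For $q_0$ small,

$$
\mathsf P''=-2p_\perp^2-2(\ell')^2-2\ell\ell''\le-\Upsilon^2/2 .
$$

Thus $\{\mathsf P>0\}$ is an interval with endpoints $y_1,y_2$, on which $\mathsf P\ge\Upsilon^2(y-y_1)(y_2-y)/4$. Hence $K\lesssim1/\Upsilon\lesssim1$. ∎

Fix $\varphi\in C_c^\infty(-1,1)$, nonnegative with integral $1$. For $0<\nu\le1/2$ put $\varphi_\nu=\nu\varphi(\nu\,\cdot)$. An *atom* is a step function $\sum\mathbf 1_{I_j}v_j$ with disjoint intervals and $\sum\|v_j\|^2\le1$.

**Lemma 5.3.** *Let $\mathsf T(t)$ be linear or antilinear operators between Hilbert spaces, with $\int\|\mathsf T(t)\|^2dt\le1$. Suppose that for constant $v$ and $|\tau|\le2\tau_0$,*

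$$
\|\varphi_\nu*(e^{i\tau t}\mathsf Tv)\|_{L^2_t}\le\nu^{1/2}\|v\| .
$$

*Then for atoms $v$ and $|\tau|\le\tau_0$, the left side is $O_{\tau_0}(\nu^{1/2}\log(1/\nu))$.*

**Proof.** At times farther than $1/\nu$ from all jumps, the convolution sees a single step. The hypothesis and summation of squares handle these times.

At the other times, we may replace $v$ by its restriction $v'$ to the $2/\nu$-neighbourhood of the jumps. This function has $2$-variation $O(1)$ and $L^2$ norm $O(\nu^{-1/2})$. By (A.2), $\|\hat v'\|_{L^2(|\tau'|\ge\nu')}\lesssim\nu'^{-1/2}$ for every $\nu'>0$. A dyadic decomposition gives

$$
\int_{|\tau'|\le\tau_0}\|\hat v'(\tau')\|\,d\tau'\lesssim\log(1/\nu).
$$

The hypothesis and Minkowski's inequality handle these frequencies. The rest of $v'$ is $O(1)$ in $L^2_t$, so its image under $\mathsf T$ is $O(1)$ in $L^1_t$. We conclude because $\|\varphi_\nu\|_{L^2}\lesssim\nu^{1/2}$. ∎

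**Proof of Proposition 5.1.** For constant unit vectors $u,v$ and $|\tau|\le b/4$, Lemma 5.2 gives

$$
\|\varphi_\nu*(e^{i\tau t}\mathfrak B(u,v))\|_{L^2}\lesssim\nu^{1/2}.
$$

Here the tails of $\hat\varphi_\nu$ are controlled by the $L^2_{t,q}$ bound that follows from (5.1).

Free waves with atomic profiles are bounded in $L^2L^6$. By (5.1), Lemma 5.3 can therefore be applied first in $v$ and then in $u$. For two atoms, this gives the bound $\nu^{1/2}\log^2(1/\nu)$.

Now let $u,v$ be paths with supremum norm and $2$-variation at most $1$, and decompose them by (A.1). The first $O(\log(1/\nu))$ terms are bounded multiples of atoms. The waves associated with the remainders are $O(\nu)$ in $L^4L^3$, so (5.1) handles them. Since $|\hat\varphi_\nu|\gtrsim1$ on $[-\nu,\nu]$,

$$
\int_{|\tau|\le\nu}\|\widehat{\mathfrak B(u,v)}(\tau)\|^2\,d\tau\lesssim\nu\log^8(1/\nu).
$$

There are $O(\lambda^{-2})$ dyadic values of $\nu$ between $\inf_{|q|\approx\lambda}\Gamma$ and $1$. Summing over them, with $\tau=\omega-\Omega$, gives

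$$
\big\|d^{-1/2}\widehat{\mathfrak B(u,v)}\big\|_{L^2(\mathcal P)}\lesssim\lambda^{-9}.
$$

By Cauchy–Schwarz, the dyadic piece $\psi_\lambda$ has absorption norm $O(\lambda\|\psi\|_{\mathcal H^{10}})$. This is summable.

For the Strichartz norms, write $\psi_\lambda=\int e^{-it\tau}e^{-it\Omega(D)}a_\tau\,d\tau$. By (2.3), $\int\|a_\tau\|_{L^2}d\tau\lesssim\lambda^9\|\psi\|_{\mathcal H^{10}}$, and the Strichartz estimates for $e^{-it\Omega(D)}$ apply. The bound on $\psi^L$ follows from (2.4). ∎

## 6. Remaining nonlinear terms

All potentials in this section are regular. For a field $X$ and an integer $n\ge0$, let $X_n$ be its restriction to the indices $(\xi,\sigma)$ with $n\le|\xi|<n+1$. We set

$$
T=e^{\beta n^2},\qquad L=n+3,
$$

and write $\lessapprox$ for an inequality up to a factor $e^{O(n+1)}$. Such factors, and derivatives at frequency $O(L)$, are absorbed by any negative power of $T$.

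Sobolev's embedding gives $\mathsf L^1\subset L^4(L^4\cap L^6)$. By Hölder's inequality, for $|\alpha|+|\alpha'|\le s$,

$$
\big\||\partial^\alpha X||\partial^{\alpha'}X'|\big\|_{L^2_{t,x}}\lesssim\|X\|_{\mathsf L^s}\|X'\|_{\mathsf L^s},\qquad|\langle X',\partial^\alpha(VX)\rangle|\lesssim\|X'\|_{\mathsf L^0}\|V\|_{L^2H^s}\|X\|_{\mathsf L^s}. \tag{6.1}
$$

### 6.1. Response to a square integrable potential

Let $\mathcal A$ be the space of fields $X=\sum X_n$ such that $X_n$ has spatial frequency at most $L$ and

$$
\|X\|_{\mathcal A}=\sup_nT^{0.49}\big(\|X_n\|_{L^4_{t,x}}+\|X_n^{\rm hi}\|_{L^2_{t,x}}\big)<\infty .
$$

Put $\mathcal X^k=\mathsf V^k+\mathcal A$. This space embeds in $\mathsf L^k$.

**Lemma 6.1.** *The maps $\Theta\mapsto G(\Theta\partial^\alpha Y)$ and $\Theta\mapsto G^*(\Theta\partial^\alpha Y)$ are bounded from $L^2H^k$ to $\mathcal X^k$. Moreover,*

$$
|\langle v,\Psi X_n\rangle|\lesssim T^{-0.1}\|v\|_{\mathcal X^0}\|\Psi\|_{\mathcal M_0}\|X\|_{\mathcal A}, \tag{6.2}
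$$

$$
|\langle v,\partial^\alpha(\Psi X)\rangle|\lesssim\|v\|_{\mathcal X^0}\|\Psi\|_{\mathcal M_0}\|X\|_{\mathcal X^s}\qquad(|\alpha|\le s). \tag{6.3}
$$

**Proof.** By (4.7), the frequencies $|q|>1$ of $\Theta$ give an element of $\mathsf V^k$. The others give an element of $\mathcal A$. Indeed, the $L^4$ bound is (4.9), and the high-modulation bound holds because the source is $\lessapprox T^{-1/2}\|\Theta\|_{L^2}$ in $L^2_{t,x}$.

For (6.2), normalise the three norms to $1$. By (2.5),

$$
\langle v,\Psi X_n\rangle=\langle v^{\rm hi},\Psi X_n\rangle+\langle v^{\rm lo},\Psi X_n^{\rm hi}\rangle+\langle v^{\rm lo},\Psi^LX_n^{\rm lo}\rangle .
$$

At frequency at most $L$, the $L^4$ operator norm of $S(h)$ grows polynomially in $L$ and $h$. The low-modulation projection therefore has norm $\lessapprox1$ on $L^4_{t,x}$. The first two terms are $\lessapprox T^{-0.49}$, since $\Psi\in L^4(L^4\cap L^6)$.

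For the third term, interpolation gives $\|\Psi^L\|_{L^2L^{12/5}}\lessapprox T^{0.51\cdot3/4}$. If $v\in\mathsf V^0\subset L^4L^3$, the term is $\lessapprox T^{0.3825-0.49}$. If $v\in\mathcal A$, it is $\lessapprox T^{0.51-0.98}$. This proves (6.2).

Estimate (6.3) follows from Leibniz's rule, (6.2) and the absorption norm. ∎

### 6.2. Response to a spin wave

Let $-\sigma$ denote the opposite spin, and let

$$
\Lambda=\omega+e_\sigma(\xi)-e_{-\sigma}(\xi+q)=\omega\mp b-2\xi\cdot q-|q|^2 .
$$

Choose a real $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Define the space-time symbols

$$
m=\eta_0\frac{1-\zeta(\Lambda/|q|^2)}{\Lambda},\qquad m_{\rm res}=\eta_0\,\zeta(\Lambda/|q|^2).
$$

On the support of $m_{\rm res}$ we have $|q|^{-1}\le4|\xi|/b$. Both symbols are therefore smooth in $(\xi,\omega,q)$, with derivatives growing polynomially in $\xi$. Their convolution kernels decay rapidly in $(t,x)$, with polynomial bounds in $\xi$, and so do their $\xi$-derivatives. We have

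$$
G(\Psi Y)=B+C,\qquad B=[m\Psi]Y,\qquad C=G([m_{\rm res}\Psi]Y).
$$

The same decomposition holds for $G^*$, with the same $B$. By Minkowski's inequality,

$$
\|B\|_{\mathsf L^s\cap L^\infty H^s}\lesssim\|\Psi\|_{\mathcal M_0}. \tag{6.4}
$$

**Lemma 6.2.** *With $C$ defined by either $G$ or $G^*$,*

$$
\|C_n\|_{\mathsf V^0}\lessapprox T^{0.01}\|\Psi\|_{\mathcal M_0},\qquad\|C_n\|_{L^\infty\mathfrak S^{12/5}}+\|C_n\|_{L^4L^3}\lesssim T^{-0.03}\|\Psi\|_{\mathcal M_0}, \tag{6.5}
$$

$$
\|C\|_{\mathsf V^{k-1}}\lesssim\|\Psi\|_{\mathcal H^k}\qquad(k\ge1), \tag{6.6}
$$

$$
\|\Psi'C\|_{\mathsf N^0}\lesssim\|\Psi'\|_{\mathcal M_0}\|\Psi\|_{\mathcal M},\qquad\|\Psi'C\|_{\mathsf N^s}\lesssim\|\Psi'\|_{\mathcal M}\|\Psi\|_{\mathcal M}. \tag{6.7}
$$

**Proof.** We normalise the norms on the right to $1$.

**Step 1.** *Proof of (6.5).* On the $n$-th shell, $m_{\rm res}\Psi=m_{\rm res}\Psi^L$. Expanding the kernel of $m_{\rm res}$ shows that $C_n$ is a superposition, of total mass $\lessapprox1$, of fields

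$$
K[\Theta](t)=S(t)\int_{-\infty}^tS(-t')\Theta(t')S(t')\,dt'\;\mathsf Y .
$$

Here $\Theta$ is a translate of $\Psi^L$. The operator $\mathsf Y$ is $Y(0)$ composed with a bounded function of the index supported in the shell. It has norm $O(T^{-1/2})$, and its range has frequency at most $n+1$.

By (4.8), the increment of $S(-t)K[\Theta]$ over an interval $I$ is $\lessapprox T^{-1/2}\|\Theta\|_{L^2(I;L^2)}$ in $\mathfrak S^2$. By the $L^4L^3$ Strichartz estimate, it is $\lesssim T^{-1/2}\|\Theta\|_{L^2(I;L^3)}$ in operator norm. We have

$$
\|\Theta\|_{L^2L^2}\lessapprox T^{0.51},\qquad\|\Theta\|_{L^2L^3}\lessapprox T^{0.255}.
$$

The two corresponding $2$-variations are thus $\lessapprox T^{0.01}$ and $\lessapprox T^{-0.245}$. Since $\|\cdot\|_{\mathfrak S^{12/5}}\le\|\cdot\|_{\mathfrak S^2}^{5/6}\|\cdot\|_{\mathfrak S^\infty}^{1/6}$, the $2$-variation in $\mathfrak S^{12/5}$ is $\lessapprox T^{-0.0325}$. Now (A.1) and (A.3) give (6.5).

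**Step 2.** *Proof of (6.6).* On $\mathcal P$, the support of $m_{\rm res}$ satisfies $|\xi|^2\ge b^2/4|q|^2-O(1)$. Insert the indicator of this set, and expand $\zeta$ as a Fourier integral. Each factor $e^{iy\Lambda/|q|^2}$ is the product of a unimodular function of $(\omega,q)$ and one of $(\xi,q)$. The first preserves weighted $L^2$ norms of $\hat\Psi$. The second is allowed in (4.7).

With the extra weight $\langle\xi+q\rangle^{k-1}$, the multiplier on the right of (4.7) is bounded by a constant times

$$
|q|^{1-2k}e^{-\beta b^2/4|q|^2}\lesssim|q|^{-2k}d .
$$

This proves (6.6).

**Step 3.** *A reduction for (6.7).* The field $\Psi'C_n$ has frequency $O(L)$. For the $\mathsf N^s$ bound it therefore suffices to show

$$
|\langle v,\Psi'C_n\rangle|\lesssim L^{-s-2}\qquad\text{when }\|v\|_{\mathsf V^0}\le1 . \tag{6.8}
$$

By (6.5), the contribution of $v^{\rm hi}$ is $O(T^{-0.03})$. The modulation of $C_n$ is at most $2q_0^2$. By (2.5), we may thus replace $\Psi'$ by $\Psi'^L$.

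**Step 4.** *The case $\Psi\in\mathcal H^{s-10}$.* The $\mathsf N^0$ bound follows from (6.6) and the absorption norm. If $\Psi'\in\mathcal M_1$, its $L^2L^3$ bound and (6.5) estimate (6.8) by $T^{0.01-0.03}$, up to a factor $e^{O(n+1)}$.

If $\Psi'\in\mathcal H^{s-10}$, the same argument applies to $\Psi'^{L/10}$. The remainder $\Psi'^L-\Psi'^{L/10}$ has frequency $O(1/L)$. By Proposition 5.1, its absorption norm is $O(L^{20-s})$. By (6.6), $\|C_n\|_{\mathsf V^0}\lesssim L^{11-s}$. The product is $L^{31-2s}\le L^{-s-2}$, because $s\ge33$.

**Step 5.** *The case $\Psi\in\mathcal M_1$, $\Psi'\in\mathcal M_0$.* It suffices to treat $K[\Theta]$. Split $\Theta=\Theta_1+\Theta_2$ according to whether $|\Theta(t,x)|$ is larger or smaller than $T^{-3/4}\|\Theta(t)\|_{L^3}$. Then

$$
\|\Theta_1\|_{L^2_{t,x}}\le T^{3/8}\|\Theta\|_{L^2L^3}\lessapprox T^{0.385},\qquad\|\Theta_2\|_{L^1L^\infty}\le T^{-3/4}\|\Theta\|_{L^1L^3}\lessapprox T^{-0.24}.
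$$

After applying a smooth multiplier equal to $1$ on the spatial spectrum of $\Theta$, we may assume that both pieces have frequencies $1/L\lesssim|q|\le1$.

By (4.8), $\|K[\Theta_1]\|_{\mathsf V^0}\lessapprox T^{-0.115}$. The absorption norm handles this term.

For $K[\Theta_2]$, first suppose that $S(-t)v(t)=\sum\mathbf 1_{I_j}v_j$ is an atom. Fix the inner time $t'$. The operator $S(-t')\Theta_2(t')S(t')\mathsf Y$ has norm $O(T^{-1/2}\|\Theta_2(t')\|_{L^\infty})$, and its range has frequency at most $L$. Apply (4.8) to $\Psi'^L$ on each $I_j\cap(t',\infty)$, and sum by Cauchy–Schwarz. Integration in $t'$ gives

$$
|\langle v,\Psi'^LK[\Theta_2]\rangle|\lessapprox T^{-1/2}\|\Psi'^L\|_{L^2_{t,x}}\|\Theta_2\|_{L^1L^\infty}\lessapprox T^{-0.23}.
$$

For general $v$, apply this to the first $O(1+n^2)$ terms of (A.1). We can arrange that the remainder is $O(T^{-2})$ in $L^4L^3$. Its contribution is negligible, since $K[\Theta_2]=K[\Theta]-K[\Theta_1]$ is bounded in $L^4L^3$ and $\|\Psi'^L\|_{L^2L^3}\lesssim T$. This proves (6.8) and completes (6.7). ∎

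### 6.3. A cancellation at low frequencies

Let $P_1,P_2$ be symmetric, off-diagonal differential operators of order at most $s$, with coefficients in $\mathcal M_0$. Let $P_0=\sum\partial^\alpha\Theta_{\alpha\alpha'}\partial^{\alpha'}$ be symmetric of order at most $s$, with coefficients in $L^2_{t,x}$. We write $\|P_j\|$ for the sum of the norms of the coefficients. Let $B_j$ be the part of $G(P_jY)$ defined by the symbol $m$.

**Lemma 6.3.** *The field $F=P_1B_2+P_2B_1$ satisfies*

$$
\|GF\|_{\mathsf V^s}+\|G^*F\|_{\mathsf V^s}\lesssim\|P_1\|\|P_2\|, \tag{6.9}
$$

$$
|\operatorname{Re}\langle GP_0Y,F\rangle|+|\operatorname{Re}\langle G^*P_0Y,F\rangle|\lesssim\|P_0\|\|P_1\|\|P_2\|. \tag{6.10}
$$

*If $F'$ is formed in the same way from $P_1',P_2'$, then*

$$
|\langle F,GF'\rangle|\lesssim\|P_1\|\|P_2\|\|P_1'\|\|P_2'\|. \tag{6.11}
$$

**Proof.** Fix $\sigma$ and conjugate by the plane wave $Y_{\xi,\sigma}$. The entry of $P_j$ from $\sigma$ to $-\sigma$ becomes a scalar differential operator $\mathsf p_j$, polynomial in $\xi$. Then $F_{\xi,\sigma}=h_\xi Y_{\xi,\sigma}$, where

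$$
h_\xi=\mathsf p_1^*m\phi_2+\mathsf p_2^*m\phi_1,\qquad\phi_j=\mathsf p_j1 .
$$

Thus $h_\xi$ is a superposition of products of two translated spin waves. The coefficients are smooth and polynomially bounded in $\xi$. Each product has frequency $|q|\le1$ and lies in

$$
L^2(L^2\cap L^{3/2})\subset L^2(L^2\cap\dot H^{-1/2}).
$$

So (6.9) follows from (4.7). In (6.11), Plancherel's theorem produces an integral $I_k$. It is $O(1/|q|)$ by Lemma 4.1, which matches the two $\dot H^{-1/2}$ norms.

For (6.10), call a function *negligible* if its Fourier transform lies in $(|\omega|+|q|)L^2$, with smooth and polynomially bounded dependence on $\xi$. By Leibniz's rule,

$$
h_\xi=\bar\phi_1m\phi_2+\bar\phi_2m\phi_1+\text{a spatial divergence},
$$

and the divergence is negligible. Since $m$ is real, its kernel satisfies $\overline{\check m(z)}=\check m(-z)$. At a space-time point $z'$,

$$
\bar\phi_1m\phi_2-\phi_2\overline{m\phi_1}=\int\check m(z)\big[\bar\phi_1(z')\phi_2(z'-z)-\bar\phi_1(z'+z)\phi_2(z')\big]dz .
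$$

The bracket is the difference between an $L^2$ function and its translate by $z$. Hence $\operatorname{Im}h_\xi$ is negligible.

The $\sigma$ component of $P_0Y_{\xi,\sigma}$ is $v_\xi Y_{\xi,\sigma}$, with $v_\xi$ polynomial in $\xi$. Only its frequencies $|q|\le1$ matter. By the symmetry of $P_0$, $\operatorname{Im}v_\xi$ is a divergence, so it is negligible too.

The expression to be estimated is a constant times

$$
\operatorname{Re}\iiint\frac{g_\sigma(\xi)\,\hat v_\xi\,\overline{\hat h_\xi}}{\omega-2\xi\cdot q-|q|^2\pm i0}\,d\xi\,d\omega\,dq .
$$

We apply Lemma 4.1 to the $\xi$ integral, using Sobolev's embedding in $\xi$ to control the seminorms. If either factor is negligible, the bound $|I_k|\lesssim(|\omega|+|q|)^{-1}$ suffices. We may therefore assume that $v_\xi$ and $h_\xi$ are real. Symmetrising under $(\omega,q)\mapsto(-\omega,-q)$ then replaces the resolvent by

$$
\frac12\Big(\frac1{\omega-2\xi\cdot q-|q|^2\pm i0}-\frac1{\omega-2\xi\cdot q+|q|^2\pm i0}\Big).
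$$

Its $\xi$ integral is bounded, because $|\partial_yI_k|\lesssim|q|^{-2}$. Cauchy–Schwarz gives (6.10). ∎

### 6.4. Proof of Proposition 3.2

**Step 1.** *The field.* Write

$$
\Phi=B+C+X,\qquad X=A+E+Z,\qquad A=G(VY),\qquad E=G(\Psi B).
$$

By (1.3),

$$
Z=\mathbf 1_{t\ge0}S(t)\Phi_0+GF_Z,\qquad F_Z=WX+V(B+C)+\Psi C .
$$

Lemma 6.1 and (6.9) give $\|A\|_{\mathcal X^s}\lesssim\rho$ and $\|E\|_{\mathsf V^s}\lesssim\rho^2$. By (6.4) and (6.5), $\|B+C\|_{\mathsf L^s}\lesssim\rho$. Estimates (6.1), (6.3) and (6.7) now yield

$$
\|F_Z\|_{\mathsf N^s}\lesssim\rho^2+\rho\|Z\|_{\mathsf V^s}.
$$

The last norm is finite for regular potentials. By (2.1), for $\rho$ small,

$$
\|X\|_{\mathcal X^s}+\|Z\|_{\mathsf V^s}+\|\Phi\|_{\mathsf L^s}\lesssim\rho,\qquad\|F_Z\|_{\mathsf N^s}\lesssim\rho^2 .
$$

For (3.3), the fields $B,E,Z$, and the part of $A$ generated by $|q|>1$, are bounded in $L^\infty H^s$. This is a Hilbert–Schmidt bound. The field $C$ is covered by (6.5). By (A.4), the $n$-th shell of the rest of $A$ is $\lessapprox T^{-1/2}\rho$ in $L^\infty\mathfrak S^3$. Summation proves (3.3).

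**Step 2.** *Duality.* Testing $M_\alpha(Q)$ against a Hermitian matrix function $\Theta$ amounts to testing $Q$ against the symmetric operator

$$
P=\sum_{\alpha'\le\alpha}\binom\alpha{\alpha'}D^{\alpha'}\Theta D^{\alpha-\alpha'} .
$$

Derivatives of $M_\alpha$ are included by replacing $\Theta$ with $[\partial_j,\Theta]$ repeatedly. In all cases needed for (3.2), the total order is at most $s$. Since $Y$ and $\Phi_0$ are supported on disjoint indices,

$$
\int\operatorname{Tr}(PQ^{\rm nl})\,dt=2\operatorname{Re}\langle G^*PY,W\Phi\rangle+\langle\Phi,\mathfrak sP\Phi\rangle. \tag{6.12}
$$

We show that this is $O(\rho^2)$ in each of two cases.

**Step 3.** *The case $\|\Theta\|_{L^2_{t,x}}\le1$.* The last term is bounded by (6.1). By Lemma 6.1,

$$
G^*PY=\sum_{|\alpha|\le s}\partial^\alpha A_\alpha,\qquad\|A_\alpha\|_{\mathcal X^0}\lesssim1 .
$$

We expand $W\Phi=V\Phi+\Psi X+\Psi C+\Psi B$.

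- After integration by parts, $V\Phi$ is handled by (6.1), and $\Psi X$ by (6.3).
- For $\Psi C$, use (6.7) on the $\mathsf V^0$ part of $A_\alpha$. On its $\mathcal A$ part, combine (6.2) with the first bound of (6.5).
- The term $\Psi B$ is (6.10) with $P_0=P$ and $P_1=P_2=\Psi$.

This proves the first half of (3.2).

**Step 4.** *The case of off-diagonal $\Theta$ with $\|\Theta\|_{\mathcal H^{10}}\le1$.* Write $P=\sum_{|\alpha|\le s}\partial^\alpha\Theta_\alpha$, with $\Theta_\alpha$ bounded in $\mathcal H^{10}\subset\mathcal M_0$. Then $G^*PY=B_P+C_P$. The field $B_P$ is bounded in $\mathsf L^0$. By (6.6), $C_P$ is a sum of derivatives of order at most $s$ of fields bounded in $\mathsf V^0$.

At the index $(\xi,\sigma)$, the fields $B,C,B_P,C_P$ are all parallel to $\mathbf e_{-\sigma}$. Since $\Psi$ and $P$ flip the spin,

$$
\langle B_P+C_P,\Psi(B+C)\rangle=\langle B+C,P(B+C)\rangle=0 .
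$$

The term $\langle B_P+C_P,V\Phi\rangle$ is bounded by (6.1). The terms $\langle C_P,\Psi X\rangle$ and $\langle X,\mathfrak sPX\rangle$ are bounded by (6.3). In $\langle PX,C\rangle$, we leave all derivatives on $X$ and on the coefficients. We then use the first bound of (6.7) on the $\mathsf V^s$ part of $X$, and (6.2) with (6.5) on its $\mathcal A$ part.

What remains of (6.12) is

$$
2\operatorname{Re}\langle F,A+E+Z\rangle,\qquad F=\Psi B_P+PB .
$$

The field $F$ is of the form considered in Lemma 6.3. Its pairings with $A$ and $E$ are bounded by (6.10) and (6.11). Finally, by (6.9),

$$
|\langle F,Z\rangle|=|\langle G^*F,F_Z\rangle|\lesssim\rho^3 .
$$

Duality in $\mathcal H^{10}$ gives the second half of (3.2).

**Step 5.** *Differences.* Every estimate above is multilinear, and the equation for $Z$ is linear in $Z$. Subtracting two such equations gives a Lipschitz constant $O(\rho)$ for $Z\in\mathsf V^s$ and $F_Z\in\mathsf N^s$. Steps 1, 3 and 4, with one factor replaced by a difference, then give the stated Lipschitz bounds. For the term $\Psi B$ we use its symmetric polarisation, which is the expression treated in Lemma 6.3. ∎

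## 7. Proof of Corollary 1.2

For $|q|<q_0$, define

$$
\mathcal L\psi(q)=\Gamma\int_0^\infty e^{t(i\Omega-\Gamma)}\mathcal F_x\psi(t,q)\,dt .
$$

Call $\psi$ *tame* if $|q|^{-3/2}\mathcal L\psi\in L^2(|q|<q_0)$. By (2.2), for every $0<\epsilon<1$,

$$
|q|^{-3/2}\,\Gamma e^{-t\Gamma}\lesssim_\epsilon\langle t\rangle^{-1+\epsilon}.
$$

Hence every element of $L^p((0,\infty);L^2)$, $1\le p<\infty$, is tame. We show that $W_{\downarrow\uparrow}=-Ur_{\downarrow\uparrow}$ is not.

Use the decomposition from the proof of Proposition 3.1. The part $V$ is tame. So is $\Psi_2$, because $|\mathcal L\psi|^2\lesssim\Gamma\int|\hat\psi|^2d\omega$. The wave generated by $q\cdot\hat F^1$ satisfies

$$
|\mathcal L\psi(q)|\lesssim|q|\int|\mathcal F_xF^1(t,q)|\,dt .
$$

It is tame because $L^{3/2}\subset\dot H^{-1/2}$.

The only remaining part is the wave $\psi^0$ generated by $F^0$. Let $k_q(t)$ be the time kernel of $\eta(\omega,q)/(\omega-b)$. A direct integration gives

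$$
|\mathcal L\psi^0(q)|=\frac{U}{2a(q)}\,\big|\mathcal F_x(R_{Q_0})_{\downarrow\uparrow}(q)\big|\,\Big|\int k_q(t)e^{it\Omega-|t|\Gamma}dt\Big| .
$$

As $q\to0$, the integral tends to $-1/b$. By hypothesis, $|\mathcal L\psi^0|$ thus has a nonzero limit. Since $|q|^{-3}$ is not locally integrable in $\mathbb R^3$, $\psi^0$ is not tame. ∎

## Appendix A. Technical results

*Paths of bounded $2$-variation* (see [13, Section 2] and [19]). Let $v$ be a right-continuous path in a Banach space, with supremum norm and $2$-variation at most $1$. Stopping each time the path has moved by $2^{-j}$ gives

$$
v=\sum_{j\ge0}v_j,\qquad v_j\text{ a step function with }O(4^j)\text{ steps},\qquad\sup_t\|v_j(t)\|\lesssim2^{-j}. \tag{A.1}
$$

Each $v_j$ is a bounded multiple of an atom. If $S(t)$ maps the Banach space into $L^4L^3$, then $\|S(t)v_j(t)\|_{L^4L^3}\lesssim2^{-j/2}$. The estimate therefore extends to $v$.

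Summing over partitions of step $h$ gives

$$
\|v(\cdot+h)-v\|_{L^2_t}\lesssim|h|^{1/2}. \tag{A.2}
$$

These facts prove the first part of (2.1). The second part follows by testing $F$ against atoms.

*Strichartz estimates for orthonormal systems.* For an operator $K$ on $L^2(\mathbb R^3)$, let $\varrho_K(t)$ be the density of $e^{it\Delta}Ke^{-it\Delta}$. We use

$$
\|\varrho_K\|_{L^2L^{3/2}}\lesssim\|K\|_{\mathfrak S^{6/5}},\qquad\|\varrho_K\|_{L^2_{t,x}}\lesssim\|\langle D\rangle^{1/4}K\langle D\rangle^{1/4}\|_{\mathfrak S^{3/2}} .
$$

The first is due to Frank, Lewin, Lieb and Seiringer [10]. The second is due to Bez, Hong, Lee, Nakamura and Sawano [3]; see also [5]. Applying the first to $XX^*$ and dualising the second, entry by entry, gives

$$
\|S(t)X\|_{L^4L^3}\lesssim\|X\|_{\mathfrak S^{12/5}}, \tag{A.3}
$$

$$
\Big\|\langle D\rangle^{-1/4}\int S(-t)\Theta(t)S(t)\,dt\,\langle D\rangle^{-1/4}\Big\|_{\mathfrak S^3}\lesssim\|\Theta\|_{L^2_{t,x}}. \tag{A.4}
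$$

For background on densities of operators at positive density, see [20].
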